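\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Kil}{\mathcal{K}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bA}{\mathbf{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

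\title{Half-sided Modular Inclusions in the Local Algebras\\ of a General Quantum Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Acal(O_r)$ be the algebra of a double cone of radius $r$ in the vacuum representation of a local, translation covariant net with positive energy. We prove that for almost every $r$ this algebra contains proper half-sided modular inclusions of both signs with respect to the vacuum. No conformal symmetry, scaling limit or knowledge of the modular group is assumed. The associated half-sided translations are limits of rescaled spacetime translations, conjugated by the modular group. They form two positive energy representations of the full translation group, and their generators bound the Hamiltonian by $P + JPJ \leq 2(P_+ + P_-)$. The same holds for the $r$-neighbourhoods of any bounded region. We describe the relative positions of these inclusions and give examples.
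\end{abstract}

\section{Introduction}
In quantum field theory, the Reeh-Schlieder theorem equips the algebra of every region with a modular group. For wedges this group consists of boosts \cite{BW75}, and for double cones in conformal theories it consists of conformal transformations \cite{HL82, BGL93}. Much of what is known about such modular groups rests on one structure. An inclusion $\Ncal \subset \Acal$ of von Neumann algebras with a common cyclic and separating vector is half-sided modular if the modular group of $\Acal$ satisfies
	\[ \Delta^{-it} \Ncal \Delta^{it} \subset \Ncal \]
for all $t \geq 0$, or for all $t \leq 0$. By the theorems of Borchers, Wiesbrock and Araki-Zsid\'o \cite{Bor92, Wie93, AZ05} (see \cite{Lon26, ANS26} for recent proofs), this is the same as a group of translations with positive generator on which the modular group acts by dilations. Such inclusions encode chiral conformal theories \cite{GLW98} and underlie the quantum null energy condition \cite{CF20}. They have also been proposed as the algebraic signature of a horizon and of maximal chaos \cite{OFL23, GL24}.

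The known examples in field theory come from geometry or from special constructions. Either a symmetry maps the region into itself, as for wedges, light cones and conformal double cones (see \cite{Bor00, BY99}), or the inclusion is produced by second quantization, free products or deformation \cite{LTU19, LS22}. A bounded region in a theory without conformal symmetry has no such symmetry, and its modular group is not expected to act geometrically. How this group is related to the translations is an old question \cite{Fre85, Bor90}. To our knowledge, it was not known for any interacting massive theory whether a double cone algebra with its vacuum contains a single proper half-sided modular inclusion.

There is a similar gap in the structure theory. Borchers \cite{Bor97} and Koot \cite{Koo25} studied the relative positions of several half-sided modular inclusions in one environment algebra or standard subspace. These results take the inclusions as given, and so they leave open which of the algebras of quantum field theory they apply to.

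In this article we show that half-sided modular inclusions are present in every local quantum field theory. Let $U$ be the representation of the translations and $\Delta$ the modular operator of the double cone of radius $r$. We prove that the limits
	\[ U_\pm(a) = \lim_{t \to \pm\infty} \Delta^{-it}\, U(e^{-2\pi |t|} a)\, \Delta^{it}, \qquad a \in \R^d, \]
exist in measure with respect to $r$. For almost every $r$ they are non-trivial positive energy representations of $\R^d$, and they act half-sidedly on the double cone algebra (Theorem \ref{thm:main}). This algebra therefore contains two families of half-sided modular subalgebras, each indexed by the forward light cone. The only assumptions are isotony, locality, translation covariance, positivity of the energy and the Reeh-Schlieder property.

The proof uses all radii at once. A translation by $a$ does not preserve the double cone, but it maps it into the one of radius $r + |a|$. Combined with a shift of $r$, it therefore preserves the direct integral over $r$ of the associated standard subspaces. We show that every contraction semigroup preserving a standard subspace has a scaling limit under the modular group, and that this limit is a standard pair (Theorem \ref{thm:semigroup}). The main difficulty is that such a limit can be trivial. We exclude this by a sum rule, in which the positivity of the energy gives the integrand a sign. It yields a bound on the Hamiltonian in terms of the generators of $U_+$ and $U_-$ (Theorem \ref{thm:energy}).

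Section \ref{sec:prereq} collects the facts on standard subspaces that we use and describes the setting. Section \ref{sec:main} contains the main theorem, a comparison with earlier work (Remark \ref{rem:compare}) and the proof. In Section \ref{sec:examples} we determine the relative positions of the new inclusions and give examples. Remark \ref{rem:open} lists what we do not prove.

\section{Standard subspaces, their endomorphisms and causal families}
\label{sec:prereq}
All Hilbert spaces are separable, and inner products are linear in the second argument. We write $\C_+$ for the open upper half plane. For a positive operator $Q$ we set $\|Q^{1/2}\psi\| = \infty$ if $\psi \notin \dom Q^{1/2}$. For a strongly continuous unitary representation $U$ of $\R^d$, the generator $P(a)$ is defined by $U(sa) = e^{isP(a)}$, and similarly $P_\pm(a)$ for $U_\pm$. Background on modular theory can be found in \cite{Lon08}.

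\subsection{Standard subspaces and their endomorphisms}
A closed real subspace $H \subset \Hil$ is \textbf{standard} if $H + iH$ is dense and $H \cap iH = \{0\}$. Its modular operator $\Delta$ and modular conjugation $J$ satisfy $\Delta^{it} H = H$, $J\Delta^{it} = \Delta^{it}J$ and $JH = H'$. Here $H'$ is the symplectic complement, which is standard with modular objects $\Delta^{-1}$ and $J$. If $\Omega$ is a standard (cyclic and separating) vector for a von Neumann algebra $\Acal$, then $\overline{\Acal_{sa}\Omega}$ is standard and has the modular objects of $(\Acal,\Omega)$.

For $T \in B(\Hil)$ we define a function on $\R \setminus \{0\}$ by
	\[ T[e^{2\pi t}] := \Delta^{-it} T \Delta^{it}, \qquad T[-e^{2\pi t}] := J\Delta^{-it} T \Delta^{it}J. \]
In the variable $z = e^{2\pi t}$, the standard criterion for $T$ to preserve $H$ reads as follows.

\begin{proposition}[{\cite[Thm. 2.12]{AZ05}, \cite[Lemma 2.1]{LW11}}]
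\label{prop:AZ}
We have $TH \subset H$ if and only if $x \mapsto T[x]$ extends to a bounded, weakly continuous function $z \mapsto T[z]$ on $\overline{\C_+} \setminus \{0\}$ that is analytic on $\C_+$.
\end{proposition}

The extension is the Poisson integral of its boundary values. Hence it is strongly continuous and $\|T[z]\| \leq \|T\|$. By uniqueness, $(T_1T_2)[z] = T_1[z]T_2[z]$ and $(T[y])[z] = T[yz]$ for $y > 0$.

\begin{lemma}
\label{lem:converse}
Fix a sign, and let $Q$ be self-adjoint with $\Delta^{-it}Q\Delta^{it} = e^{\pm 2\pi t}Q$ and $JQJ = Q$. Then $e^{\pm iQ}H \subset H$ if and only if $Q \geq 0$.
\end{lemma}
\begin{proof}
We have $e^{iQ}[x] = e^{ixQ}$ for the upper sign and $e^{-iQ}[x] = e^{-iQ/x}$ for the lower sign. Either function has a bounded analytic extension to $\C_+$ exactly when $Q \geq 0$.
\end{proof}

\subsection{Half-sided modular inclusions}
\begin{definition}
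Let $\Omega$ be standard for $\Ncal \subset \Acal$, and let $\Delta$ be the modular operator of $\Acal$. The inclusion is \textbf{positive} (respectively \textbf{negative}) \textbf{half-sided modular} if $\Delta^{-it}\Ncal\Delta^{it} \subset \Ncal$ for all $t \geq 0$ (respectively $t \leq 0$). It is \textbf{proper} if $\Ncal \neq \Acal$.
\end{definition}

A unitary that preserves $\overline{\Acal_{sa}\Omega}$ need not map $\Acal$ into itself. The following known lemma (compare \cite{Lon08} and \cite[Sec. 2]{Koo25}) allows us to pass from subspaces to algebras when there is a common environment.

\begin{lemma}
\label{lem:lift}
Let $\Bcal_1, \Bcal_2 \subset \Bcal$ be von Neumann algebras, with $\Omega$ separating for $\Bcal$. If $\overline{(\Bcal_1)_{sa}\Omega} \subset \overline{(\Bcal_2)_{sa}\Omega}$, then $\Bcal_1 \subset \Bcal_2$.
\end{lemma}
\begin{proof}
For $y \in (\Bcal_1)_{sa}$ choose $y_n \in (\Bcal_2)_{sa}$ with $y_n\Omega \to y\Omega$. Then $y_n \to y$ on the dense subspace $\Bcal'\Omega$. So $(y_n - i)^{-1} \to (y-i)^{-1}$ strongly, and $y \in \Bcal_2$.
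\end{proof}

\subsection{Causal families}
On $\R^d$ we use the norm $|a| := |a^0| + |\vec a|$, whose balls are double cones. We write $V_+$ for the open forward light cone and $e_0$ for the unit vector in the time direction.

\begin{definition}
Let $I \subset \R$ be an open interval and $U$ a strongly continuous unitary representation of $\R^d$ on $\Hil$. Standard subspaces $(H_r)_{r \in I}$ form a \textbf{causal family} if
	\[ U(a)H_r \subset H_{r+s} \quad \text{whenever } |a| \leq s \text{ and } r, r+s \in I. \]
Von Neumann algebras $(\Acal_r)_{r \in I}$ with a common $U$-invariant standard vector $\Omega$ form a causal family if $U(a)\Acal_rU(-a) \subset \Acal_{r+s}$ under the same conditions. In that case the subspaces $H_r = \overline{(\Acal_r)_{sa}\Omega}$ form one too. We write $\Delta_r, J_r$ for the modular objects of $H_r$.
\end{definition}

\begin{definition}
A \textbf{vacuum net} in dimension $d \geq 2$ consists of von Neumann algebras $\Acal(O) \subset B(\Hil)$ for the non-empty bounded open sets $O \subset \R^d$, a non-trivial strongly continuous unitary representation $U$ of $\R^d$ and a $U$-invariant unit vector $\Omega$, such that:
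\begin{enumerate}[a)]
\item $\Acal(O) \subset \Acal(\widetilde O)$ if $O \subset \widetilde O$, and algebras of spacelike separated regions commute;
\item $U(a)\Acal(O)U(-a) = \Acal(O + a)$;
\item $P(a) \geq 0$ for $a \in \overline{V_+}$;
\item $\Omega$ is cyclic for every $\Acal(O)$.
\end{enumerate}
\end{definition}

\begin{example}
\label{ex:net}
Let $O \subset \R^d$ be any non-empty bounded set and
	\[ O_r := \{ x + a \mid x \in O,\ |a| < r \}, \qquad r > 0. \]
For $O = \{0\}$ these are the double cones of radius $r$. In a vacuum net, $\Omega$ is separating for $\Acal(O_r)$ by locality, and $O_r + a \subset O_{r + |a|}$. So $(\Acal(O_r))_{r > 0}$ is a causal family. We will only use these algebras and their translates, so for $O = \{0\}$ a net defined on double cones suffices.
\end{example}

\section{Half-sided translations from the asymptotics of the modular group}
\label{sec:main}
Our main result is the following.

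\begin{theorem}
\label{thm:main}
Consider a vacuum net and regions $O_r$ as in Example \ref{ex:net}. For almost every $r > 0$ there are strongly continuous unitary representations $U_{\pm} = U_{\pm,r}$ of $\R^d$ that fix $\Omega$ and have the following properties.
\begin{enumerate}[a)]
\item For all $a \in \R^d$, $\psi \in \Hil$ and $R > 0$,
	\[ \lim_{t \to \pm\infty} \int_0^R \big\| \Delta_r^{-it}U(e^{-2\pi|t|}a)\Delta_r^{it}\psi - U_{\pm,r}(a)\psi \big\|^2 \, dr = 0. \]
\item We have $P_\pm(a) \geq 0$ for $a \in \overline{V_+}$, and for all $a \in \R^d$ and $t \in \R$,
	\[ \Delta_r^{it}U_\pm(a)\Delta_r^{-it} = U_\pm(e^{\mp 2\pi t}a), \qquad J_rU_\pm(a)J_r = U_\pm(-a). \]
\item For every $a \in V_+$, the algebra
	\[ \Ncal_\pm(a) := U_\pm(\pm a)\Acal(O_r)U_\pm(\mp a) \]
is a proper subalgebra of $\Acal(O_r)$. The inclusion $\Ncal_+(a) \subset \Acal(O_r)$ is positive half-sided modular, and $\Ncal_-(a) \subset \Acal(O_r)$ is negative half-sided modular.
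\item Let $P = P(e_0)$ and $P_\pm = P_\pm(e_0)$. For all $\psi \in \Hil$,
	\begin{equation}
	\label{eq:energy}
	\|P^{1/2}\psi\|^2 + \|P^{1/2}J_r\psi\|^2 \leq 2\|P_+^{1/2}\psi\|^2 + 2\|P_-^{1/2}\psi\|^2,
	\end{equation}
and the right-hand side is finite on a dense subspace. In particular, a vector that is invariant under both $U_+$ and $U_-$ is invariant under $U$.
\end{enumerate}
\end{theorem}

\begin{remark}
\label{rem:compare}
Suppose that a positively generated group satisfies $U(s)H \subset H$ for $s \geq 0$. Then Borchers' theorem \cite{Bor92, Flo98} says that $\Delta^{-it}U(e^{-2\pi t}s)\Delta^{it}$ does not depend on $t$. Theorem \ref{thm:main} is an asymptotic form of this statement for regions that no translation preserves. Fredenhagen \cite{Fre85} compared the modular group of a double cone with the boosts of a wedge, on observables close to their common edge. That comparison is approximate, whereas the inclusions above are exact.

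The idea of isolating the terms that grow like $e^{2\pi|t|}$ under the modular flow is not new. De Boer and Lamprou \cite{BL19} argued that no faster exponential growth occurs in a variation of the modular Hamiltonian, and called the extremal terms modular scrambling modes. One can regard $P_\pm(a)$ as the scrambling modes of a rigid displacement of the region. Here they are constructed as self-adjoint operators, shown to be non-zero, and shown to generate endomorphisms of the algebra. Neeb \cite{Nee19} considered one-parameter semigroups that preserve a standard subspace and lie, together with the modular group, in a finite dimensional Lie group. He proved that their generators have three components, of degrees $-1$, $0$ and $1$. Theorem \ref{thm:semigroup} below recovers the outer two without a Lie group. Earlier results on endomorphism semigroups whose generator need not be positive are in \cite{Dav96, BY99}.
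\end{remark}

We prove Theorem \ref{thm:main} in four steps. The limits are constructed in Theorem \ref{thm:semigroup} and Proposition \ref{prop:limit}, and lifted to the algebras in Proposition \ref{prop:algebras}. The bound \eqref{eq:energy} is Theorem \ref{thm:energy}. All of this holds for general causal families. Locality enters only in the last step, Lemma \ref{lem:local}.

The first step is an operator version of the Julia-Carath\'eodory theorem on angular derivatives.

\begin{theorem}
\label{thm:semigroup}
Let $H \subset \Hil$ be a standard subspace, and let $(T(s))_{s \geq 0}$ be a strongly continuous semigroup of contractions with $T(s)H \subset H$. Then there are positive self-adjoint operators $Q_\pm$ such that, for every $s \geq 0$,
	\[ \lim_{t \to \pm\infty} \Delta^{-it}T(e^{-2\pi|t|}s)\Delta^{it} = e^{\pm isQ_\pm} \]
in the strong operator topology, and the adjoints converge strongly too. Moreover $\Delta^{-it}Q_\pm\Delta^{it} = e^{\pm 2\pi t}Q_\pm$, $JQ_\pm J = Q_\pm$, and $\dom Q_+^{1/2} \cap \dom Q_-^{1/2}$ is dense.
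\end{theorem}
\begin{proof}
For $z \in \C_+$, the operators $T(s)[z]$ form a contraction semigroup. It is strongly continuous, by dominated convergence in the Poisson integral. Write it as $e^{-sG(z)}$, with $G(z)$ maximal accretive, and set
	\[ R(z) := i\int_0^\infty e^{isz}\,T(s)[z] \, ds = i\,(G(z) - iz)^{-1}. \]
This function is analytic on $\C_+$, with $\im R(z) \geq 0$ and $\|R(z)\| \leq 1/\im z$. By Nevanlinna's theorem, $\langle \psi, R(z)\psi\rangle$ is the Cauchy transform of a positive measure of mass at most $\|\psi\|^2$. Polarization and Naimark's dilation theorem then give a self-adjoint operator $A$ on some Hilbert space and a contraction $B$ such that $R(z) = B^*(A - z)^{-1}B$. Hence, strongly as $y \to \infty$,
	\begin{equation}
	\label{eq:resolvent}
	\big(1 + G(iy)/y\big)^{-1} = -iyR(iy) = B^*(1 + iA/y)^{-1}B \longrightarrow B^*B.
	\end{equation}
As $R(i)$ is injective, so is $B$. Thus $B^*B = (1 + Q_+)^{-1}$ for a positive self-adjoint operator $Q_+$. The Trotter-Kato theorem \cite[Thm. III.4.8]{EN00} now gives
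	\begin{equation}
	\label{eq:interior}
	T(s/y)[iy] \longrightarrow e^{-sQ_+} \qquad (y \to \infty,\ s \geq 0).
	\end{equation}

Next we pass to the boundary. Fix $s \geq 0$ and put $W_y := T(s/y)[y]$ for $y > 0$. These contractions preserve $H$. For $c > 0$ we have $W_y[ic] = T(sc/(cy))[icy]$, which tends to $e^{-scQ_+}$ by \eqref{eq:interior}. Let $W$ be the weak limit of $W_y$ along some sequence $y \to \infty$. Then $WH \subset H$, and dominated convergence in the Poisson integral gives $W[ic] = e^{-scQ_+}$. By the identity theorem $W[z] = e^{iszQ_+}$ on $\C_+$, and hence also on $\R \setminus \{0\}$. Taking $z = 1$, $z = e^{2\pi t}$ and $z = -1$, we obtain $W = e^{isQ_+}$ and the two commutation relations. So $W_y \to e^{isQ_+}$ weakly. Since the limit is unitary and the $W_y$ are contractions, both $W_y$ and $W_y^*$ converge strongly.

For $t \to -\infty$, apply what we have proved to the semigroup $T(s)^*$, which preserves $H'$, and take adjoints.

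Finally, let $K := (1 + G(i))^{-1}$, which has dense range. Accretivity of $G(i)^*$ gives $KK^* \leq \re K$, and \eqref{eq:resolvent} at $y = 1$ gives $\re K \leq B^*B$. So $KK^* \leq (1 + Q_+)^{-1}$, which implies that the range of $K$ lies in $\dom Q_+^{1/2}$. The Poisson measure at $i$ is invariant under $x \mapsto 1/x$, so passing to $T^*$ and $H'$ replaces $K$ by $K^*$. As $\re K^* = \re K$, we also get $KK^* \leq (1 + Q_-)^{-1}$, and the range of $K$ lies in $\dom Q_-^{1/2}$.
\end{proof}

Now let $(H_r)_{r \in I}$ be a causal family. To have a unitary shift available, we let $H_r$ for $r \notin I$ be an arbitrary fixed standard subspace. On $L^2(\R,\Hil)$ we consider the direct integrals $\bD$ and $\bJ$ of the $\Delta_r$ and $J_r$. They leave $\Kil := L^2(I,\Hil)$ invariant, and there they are the modular objects of the standard subspace
	\[ \bH := \{ \xi \in \Kil \mid \xi(r) \in H_r \text{ for almost all } r \} \]
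(see Appendix \ref{app:integrals}). For $v = (s,a) \in \R \times \R^d$ and $t \in \R$ we define unitaries on $L^2(\R,\Hil)$ by
	\[ (X(v)\xi)(r) := U(a)\xi(r - s), \qquad X_t(v) := \bD^{-it}X(e^{-2\pi|t|}v)\bD^{it}. \]
Let $\Gamma := \{ (s,a) \mid |a| \leq s \}$, and for $v \in \Gamma$ let $T(v)$ be the compression of $X(v)$ to $\Kil$. Because $I$ is an interval, $\lambda \mapsto T(\lambda v)$ is a strongly continuous contraction semigroup. Because the family is causal,
	\begin{equation}
	\label{eq:causal}
	T(v)\bH \subset \bH \qquad (v \in \Gamma).
	\end{equation}

\begin{proposition}
\label{prop:limit}
For all $v \in \R \times \R^d$ and $\xi \in \Kil$ the limits $W_\pm(v)\xi := \lim_{t \to \pm\infty} X_t(v)\xi$ exist. They define strongly continuous unitary representations on $\Kil$ by decomposable operators, and
	\begin{equation}
	\label{eq:relations}
	\bD^{it}W_\pm(v)\bD^{-it} = W_\pm(e^{\mp 2\pi t}v), \qquad \bJ W_\pm(v)\bJ = W_\pm(-v).
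	\end{equation}
The group $\lambda \mapsto W_\pm(\pm\lambda v)$ is positively generated if $v \in \Gamma$. The group $\lambda \mapsto W_\pm(0,\lambda a)$ is positively generated if $P(a) \geq 0$.
\end{proposition}
\begin{proof}
For $v \in \Gamma$, Theorem \ref{thm:semigroup} and \eqref{eq:causal} show that the compression of $X_t(v)$ to $\Kil$ converges strongly to a unitary $W_\pm(v)$. No norm is lost in the limit, so $X_t(v)\xi \to W_\pm(v)\xi$ for $\xi \in \Kil$. Each $X_t$ is a unitary representation. Therefore the $v$ for which $X_t(v)|_\Kil$ converges strongly to a unitary on $\Kil$ form a group, on which the limit is multiplicative. This group contains $\Gamma$, and so it is all of $\R \times \R^d$.

For $v \in \Gamma$, Theorem \ref{thm:semigroup} also gives \eqref{eq:relations}, and says that $\lambda \mapsto W_\pm(\pm\lambda v)$ is strongly continuous and positively generated. Since $\Gamma$ contains a basis, $W_\pm$ is strongly continuous and \eqref{eq:relations} holds for all $v$. If $P(a) \geq 0$, the groups $\lambda \mapsto X_t(0,\lambda a)$ are positively generated, and this passes to strong limits.

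Multiplication by $f \in C_c(\R)$ commutes with $\bD^{it}$, and $X(s,a)f = f(\cdot - s)X(s,a)$. So $\|X_t(v)f - fX_t(v)\| \to 0$. Thus $W_\pm(v)$ commutes with all such $f$ and is decomposable.
\end{proof}

We decompose $W_\pm = \int_I^\oplus W_{\pm,r}\,dr$ into strongly continuous representations and define
	\[ U_{\pm,r}(a) := W_{\pm,r}(0,a). \]
The relations \eqref{eq:relations} and the positivity statements need only be checked on countable dense sets of parameters. They therefore hold in all fibres outside one null set, which we discard. By Lemma \ref{lem:converse}, in these fibres we have for every $a \in \R^d$
	\begin{equation}
	\label{eq:order}
	U_{\pm,r}(\pm a)H_r \subset H_r \quad \Longleftrightarrow \quad P_{\pm,r}(a) \geq 0.
	\end{equation}

The translations themselves do not preserve the algebras, so it is not immediate that their limits do. The limit of the shift in $r$ provides the common environment needed in Lemma \ref{lem:lift}.

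\begin{proposition}
\label{prop:algebras}
Let $(\Acal_r)_{r \in I}$ be a causal family of von Neumann algebras. For almost every $r$, the representations $U_{\pm,r}$ fix $\Omega$, and
	\[ U_{\pm,r}(\pm a)\Acal_rU_{\pm,r}(\mp a) \subset \Acal_r \quad \text{whenever } P_{\pm,r}(a) \geq 0. \]
\end{proposition}
\begin{proof}
Let $\bA := \int_I^\oplus \Acal_r\,dr$ (see Appendix \ref{app:integrals}). For $y \in \bA$ and $v = (s,a) \in \Gamma$, the operator $T(v)yT(v)^*$ is given by the field $U(a)y(r-s)U(-a)$ if $r - s \in I$, and by zero otherwise. So it lies in $\bA$. The modular group normalizes $\bA$, and the convergence in Theorem \ref{thm:semigroup} includes the adjoints. Hence $W_\pm(v)\bA W_\pm(v)^* \subset \bA$. Also, $W_\pm(v)$ fixes $f \otimes \Omega$ for $f \in C_c(I)$, since $X_t(v)$ only shifts $f$ by $e^{-2\pi|t|}s$. Using countably many generating fields and countably many $v$, we conclude that for almost every $r$, with $W := W_{\pm,r}$,
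	\[ W(v)\Omega = \Omega, \qquad W(v)\Acal_rW(v)^* \subset \Acal_r \qquad \text{for all } v \in \Gamma. \]

Let $P_{\pm,r}(a) \geq 0$ and $s := |a|$. The vector $\Omega$ is separating for the algebra $\Bcal := W(s,0)^*\Acal_rW(s,0)$. Since $(s,0) \in \Gamma$, this algebra contains $\Acal_r$. Since $(s,\pm a) \in \Gamma$ and $U_{\pm,r}(\pm a) = W(s,0)^*W(s,\pm a)$, it also contains $U_{\pm,r}(\pm a)\Acal_rU_{\pm,r}(\mp a)$. Now \eqref{eq:order} and Lemma \ref{lem:lift} give the claim.
\end{proof}

So far nothing prevents $U_\pm$ from being trivial. For instance, the semigroup $T(s) = \Delta^{is}$ has $Q_\pm = 0$. To obtain a lower bound we build a bounded analytic function of the variable $x = e^{2\pi t}$. Its values at $\infty$ and $0$ are controlled by $P_+$ and $P_-$, and positivity of the energy fixes the sign of its imaginary part on each half line. A dispersion relation then bounds the energy at finite modular times by $P_+$ and $P_-$.

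\begin{theorem}
\label{thm:energy}
Let $(H_r)_{r \in I}$ be a causal family and let $a \in \R^d$ satisfy $P := P(a) \geq 0$. For almost every $r$, the inequality \eqref{eq:energy} holds for all $\psi \in \Hil$ with $P_\pm := P_{\pm,r}(a)$, and its right-hand side is finite on a dense subspace.
\end{theorem}
\begin{proof}
By homogeneity we may assume $|a| \leq 1$. Until Step 5, $P$ and $P_\pm$ denote the direct integrals over $r$. Define strongly commuting pairs of self-adjoint operators by
	\[ X(s,ua) = e^{i(sQ + uP)}, \qquad W_\pm(s,ua) = e^{i(\pm sQ_\pm + uP_\pm)} \qquad (s,u \in \R). \]
Since $(1,ua) \in \Gamma$ for $|u| \leq 1$, Proposition \ref{prop:limit} gives $0 \leq P_\pm \leq Q_\pm$. Fix a unit vector $\xi \in \Kil$.

\emph{Step 1: a family of probability measures.} For $x = e^{2\pi t}$, let $\nu_x$ be the joint spectral measure of $(Q,P)$ in the vector $\bD^{it}\xi$, and let $\nu_{-x}$ be that of $(-Q,-P)$ in the vector $\bD^{it}\bJ\xi$. For all real $x \neq 0$ this means
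	\[ \widehat\nu_x(s,u) := \int e^{i(sq + up)}\,d\nu_x(q,p) = \langle \xi, X(s,ua)[x]\,\xi\rangle, \]
where the bracket is formed with $\bD$ and $\bJ$. Let $\nu^\pm$ be the joint spectral measure of $(\pm Q_\pm, P_\pm)$ in $\xi$. We use three properties.
\begin{enumerate}[(i)]
\item The measure $\nu_x$ is supported in $\{xp \geq 0\}$, because $P \geq 0$.
\item For $|u| \leq s$, the function $x \mapsto \widehat\nu_x(s,u)$ is the boundary value of an analytic function on $\C_+$ that is bounded by $1$. Indeed, $X(s,ua)$ may be replaced by its compression $T(s,ua)$, so \eqref{eq:causal} and Proposition \ref{prop:AZ} apply.
\item As $|x| \to \infty$, the image of $\nu_x$ under division by $x$ converges weakly to $\nu^+$. As $x \to 0$, the image of $\nu_x$ under multiplication by $x$ converges weakly to $\nu^-$. The measure $\nu^\pm$ is supported in $\{0 \leq p \leq \pm q\}$.
\end{enumerate}
The convergence in (iii) follows from Proposition \ref{prop:limit} and L\'evy's continuity theorem. For negative $x$ one also uses $\bJ W_\pm(-v)\bJ = W_\pm(v)$.

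\emph{Step 2: a test function.} Choose $\rho \in C_c^\infty((-1,1))$ with $\rho \geq 0$ and $\int \rho = 1$, and put $\widehat\rho(k) := \int \rho(u)e^{iuk}\,du$. On the open set $D := \{ (w,p) \in \C \times \R \mid w \notin [-|p|,|p|] \}$ define the continuous function
	\[ g(w,p) := \int \frac{p\,\rho(u)}{w + up}\,du. \]
It satisfies $g(\lambda w,\lambda p) = g(w,p)$ for real $\lambda \neq 0$. For $w \in \C_+$ we have $g = \lim_{\varepsilon \to 0^+} g_\varepsilon$, where
	\begin{equation}
	\label{eq:geps}
	g_\varepsilon(w,p) := -i\int_\varepsilon^\infty e^{isw}\,p\,\widehat\rho(sp)\,ds = \int_\varepsilon^\infty \frac{ds}{s} \int \rho'(u)\,e^{is(w + up)}\,du.
	\end{equation}
The first expression shows that $|g_\varepsilon| \leq \|\widehat\rho\|_{1}$. By conjugation and continuity, $|g| \leq \|\widehat\rho\|_1$ on all of $D$.

For parameters $N, \kappa > 0$ we set
	\[ c(z) := N\Big(z - \frac1z + i\kappa\Big), \qquad \phi(x) := \int g(q + c(x),p)\,d\nu_x(q,p). \]
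The function $c$ is analytic on $\C_+$ with $\im c \geq N\kappa$. If $g$ is replaced by $g_\varepsilon$, then $\phi$ becomes
	\[ \phi_\varepsilon(x) = \int_\varepsilon^\infty \frac{ds}{s}\, e^{isc(x)} \int \rho'(u)\,\widehat\nu_x(s,us)\,du. \]
This integral converges absolutely, so $\phi_\varepsilon \in H^\infty(\C_+)$ by (ii). Since $\phi_\varepsilon \to \phi$ boundedly and pointwise on $\R \setminus \{0\}$, we have $\phi \in H^\infty(\C_+)$.

\emph{Step 3: the sum rule.} We have $c(x)/x \to N$ as $|x| \to \infty$, and $xc(x) \to -N$ as $x \to 0$. By (iii), the points $(q \pm N,p)$ lie in $D$ for $\nu^\pm$-almost all $(q,p)$. As $g$ is homogeneous, bounded and continuous on $D$, the two-sided limits
	\[ \phi(\infty) = \int g(q + N,p)\,d\nu^+, \qquad \phi(0) = \int g(q - N,p)\,d\nu^- \]
exist. On the support of $\nu^\pm$ we have $\pm(q \pm N + up) \geq N$ for $|u| \leq 1$, and so $0 \leq \pm g(q \pm N,p) \leq p/N$. Therefore both limits are real and
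	\begin{equation}
	\label{eq:ends}
	N\big(\phi(\infty) - \phi(0)\big) \leq \|P_+^{1/2}\xi\|^2 + \|P_-^{1/2}\xi\|^2.
	\end{equation}
On the other hand, by (i),
	\begin{equation}
	\label{eq:imag}
	-\operatorname{sgn}(x)\im\phi(x) = \int\!\!\int \frac{N\kappa\,|p|\,\rho(u)}{(q + up + N(x - 1/x))^2 + N^2\kappa^2}\,du\,d\nu_x \geq 0.
	\end{equation}
The Schwarz integral formula for bounded analytic functions gives, for $0 < y < y'$,
	\[ \re\phi(iy') - \re\phi(iy) = \frac1\pi \int_\R \Big( \frac{x}{x^2 + y'^2} - \frac{x}{x^2 + y^2} \Big)\im\phi(x)\,dx. \]
The integrand is non-negative, and it increases as $y \to 0$ and $y' \to \infty$. By the Poisson formula, the left-hand side tends to $\phi(\infty) - \phi(0)$. Monotone convergence yields
	\begin{equation}
	\label{eq:sumrule}
	\frac1\pi \int_\R |\im\phi(x)|\,\frac{dx}{|x|} = \phi(\infty) - \phi(0).
	\end{equation}

\emph{Step 4: removing the parameters.} Let $E(x) := \int |p|\,d\nu_x \in [0,\infty]$. Multiply \eqref{eq:sumrule} by $N$, insert \eqref{eq:imag} and \eqref{eq:ends}, and let $N \to \infty$. Fatou's lemma gives
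	\[ \frac1\pi \int_\R \frac{\kappa}{(x - 1/x)^2 + \kappa^2}\,E(x)\,\frac{dx}{|x|} \leq \|P_+^{1/2}\xi\|^2 + \|P_-^{1/2}\xi\|^2. \]
As $\kappa \to 0$, the mass that the kernel gives to a small interval around $1$, or around $-1$, tends to $\frac12$. The function $E$ is lower semicontinuous, since $\nu_x$ is weakly continuous in $x$. So the lower limit of the left-hand side is at least $\frac12(E(1) + E(-1))$. Since $E(1) = \|P^{1/2}\xi\|^2$ and $E(-1) = \|P^{1/2}\bJ\xi\|^2$, we have proved
	\begin{equation}
	\label{eq:integrated}
	\|P^{1/2}\xi\|^2 + \|P^{1/2}\bJ\xi\|^2 \leq 2\|P_+^{1/2}\xi\|^2 + 2\|P_-^{1/2}\xi\|^2 \qquad (\xi \in \Kil).
	\end{equation}

\emph{Step 5: the fibres.} Both sides of \eqref{eq:energy} are Borel functions of $(r,\psi)$. Suppose that the inequality fails, for some $\psi$, at each $r$ in a set that is not null. The Jankov-von Neumann selection theorem \cite[Thm. 18.1]{Kec95} then gives a measurable field of unit vectors that violate it. Restrict this field to a set of finite positive measure on which the right-hand side is bounded. The result contradicts \eqref{eq:integrated}.

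By Theorem \ref{thm:semigroup} and $P_\pm \leq Q_\pm$, there is a dense sequence $(\xi_n)$ in $\Kil$ on which the right-hand side of \eqref{eq:integrated} is finite. For almost every $r$, the vectors $\xi_n(r)$ are total in $\Hil$ and the right-hand side of \eqref{eq:energy} is finite on each of them.
\end{proof}

Theorem \ref{thm:energy} shows that $P_+$ and $P_-$ cannot both vanish unless $P$ does. For a general causal family one of them can vanish, as it does for a standard pair. In a bounded region, locality excludes this.

\begin{lemma}
\label{lem:local}
In the setting of Theorem \ref{thm:main}, suppose that b) and d) hold at the radius $r$. Then $P_+ \neq 0$ and $P_- \neq 0$.
\end{lemma}
\begin{proof}
We drop the index $r$ from $H_r$, $\Delta_r$ and $J_r$. Suppose that $P_+ = 0$. For $\eta \in H \cap \dom P_-$, b) and d) give
	\[ \|P^{1/2}\Delta^{it}\eta\|^2 \leq 2\|P_-^{1/2}\Delta^{it}\eta\|^2 = 2e^{-2\pi t}\|P_-^{1/2}\eta\|^2. \]
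Choose $b = (0,\vec b)$ so large that $O_r + b$ is spacelike to $O_r$. Then $U(b)H \subset H'$ by locality. The spectrum condition and $|e^{ik} - 1|^2 \leq 2|k|$ imply
	\[ \|(U(b) - 1)\Delta^{it}\eta\|^2 \leq 2|\vec b|\,\|P^{1/2}\Delta^{it}\eta\|^2 \longrightarrow 0 \qquad (t \to +\infty). \]
So $\eta$ is the limit of the vectors $\Delta^{-it}U(b)\Delta^{it}\eta$, which lie in $H'$.

By Lemma \ref{lem:converse} we have $e^{-isP_-}H \subset H$ for $s \geq 0$. Averaging over $0 \leq s \leq \varepsilon$ shows that $H \cap \dom P_-$ is dense in $H$. Hence $H \subset H' = JH$. Applying $J$ gives $H = H'$, and so $\Delta = 1$. Now b) forces $P_- = 0$, and d) gives $P = 0$. By the spectrum condition $U$ is trivial, which is a contradiction. The argument for $P_- \neq 0$ is the same, with $t \to -\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the preceding results to the causal family $(\Acal(O_r))_{r > 0}$. Part a) is Proposition \ref{prop:limit} for $v = (0,a)$ and $\xi = \chi_{(0,R)} \otimes \psi$. Part b) is the same proposition in the fibres. Part d) is Theorem \ref{thm:energy} for $a = e_0$; its last statement holds because $P\psi = 0$ implies invariance under $U$, by the spectrum condition.

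For $a \in \overline{V_+}$, Proposition \ref{prop:algebras} shows that $\Omega$ is fixed by $U_\pm$ and that $\Ncal_\pm(a) \subset \Acal(O_r)$. In particular $\Omega$ is standard for $\Ncal_\pm(a)$, and $\Ncal_\pm(\lambda a) \subset \Ncal_\pm(a)$ for $\lambda \geq 1$. By b),
	\[ \Delta_r^{-it}\Ncal_\pm(a)\Delta_r^{it} = \Ncal_\pm(e^{\pm 2\pi t}a), \]
so the inclusions are half-sided modular with the stated signs. Suppose that $a \in V_+$ and $\Ncal_\pm(a) = \Acal(O_r)$. Then \eqref{eq:order} applies to both $a$ and $-a$, so $P_\pm(a) = 0$. But $a - \varepsilon e_0 \in V_+$ for some $\varepsilon > 0$, so $0 \leq \varepsilon P_\pm \leq P_\pm(a)$. This contradicts Lemma \ref{lem:local} and proves c).
\end{proof}

\section{Relative positions and concrete examples}
\label{sec:examples}
In the first two results of this section we fix a vacuum net and a radius $r$ for which Theorem \ref{thm:main} and Proposition \ref{prop:algebras} hold. Koot \cite[Thm. 3.1]{Koo25} characterized the order between two non-degenerate half-sided modular inclusions by an inclusion of spectral subspaces, and showed that an inequality between the generators is in general not sufficient. Within each of our two families the generators commute, and the inequality does suffice.

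\begin{corollary}
\label{cor:positions}
Let $a,b \in V_+$.
\begin{enumerate}[a)]
\item We have $\Ncal_\pm(a) \subset \Ncal_\pm(b)$ if and only if $P_\pm(a - b) \geq 0$, and then this inclusion is itself half-sided modular. It holds if $a - b \in \overline{V_+}$, and it is proper if $a - b \in V_+$.
\item If $\ker P = \C\Omega$, then $\bigcap_{c \in V_+} \big(\Ncal_+(c) \cap \Ncal_-(c)\big) = \C 1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Conjugation by $U_\pm(\mp b)$ fixes $\Omega$ and turns the pair in a) into $U_\pm(\pm(a-b))\Acal(O_r)U_\pm(\mp(a-b))$ and $\Acal(O_r)$. So a) follows from \eqref{eq:order}, Proposition \ref{prop:algebras} and the proof of Theorem \ref{thm:main} c).

Let $y$ be a self-adjoint element of the intersection in b). Then $e^{isP_\pm}y\Omega \in H_r$ for all $s \in \R$. For $\eta \in H_r'$, the function $s \mapsto \langle \eta, e^{isP_\pm}y\Omega\rangle$ is real and extends to a bounded analytic function on $\C_+$, so it is constant. Thus $P_\pm y\Omega = 0$. By \eqref{eq:energy} we get $y\Omega \in \C\Omega$, and $y$ is a scalar.
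\end{proof}

As a by-product we obtain the type of the algebra. In \cite{Fre85, BV95} this is derived from assumptions on the short distance scaling limit.

\begin{corollary}
\label{cor:spectrum}
If $\ker P = \C\Omega$, then $\ln\Delta_r$ has purely absolutely continuous spectrum on $\Omega^\perp$, equal to $\R$. Moreover $\Acal(O_r)$ is a factor of type $\mathrm{III}_1$ on which the vacuum has trivial centralizer.
\end{corollary}
\begin{proof}
On the non-zero subspace $(\ker P_\pm)^\perp$, the groups $\Delta_r^{it}$ and $P_\pm^{is}$ satisfy the Weyl relations. By the Stone-von Neumann theorem, $\ln\Delta_r$ has Lebesgue spectrum there. By \eqref{eq:energy}, these two subspaces have closed span $\Omega^\perp$. So the centralizer is trivial, and with it the centre. When the centralizer is a factor, Connes' invariant $S$ equals the spectrum of the modular operator \cite{Con73}, which here is $[0,\infty)$.
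\end{proof}

\begin{example}
\label{ex:conformal}
In a conformal net the limits can be computed. Write $\tau(a)$ for translations and $\delta(\lambda)$ for dilations. Let $k$ be the special conformal transformation that maps $V_+$ onto the double cone with tips $0$ and $2re_0$. Then $h := \tau(-re_0)k$ maps $V_+$ onto the double cone $O_r$, and $\Delta_r^{it} = U(h\,\delta(e^{-2\pi t})h^{-1})$ \cite{HL82, BGL93}. With $k_t := \delta(e^{2\pi t})k\,\delta(e^{-2\pi t})$ we find
	\[ \Delta_r^{-it}U(e^{-2\pi t}a)\Delta_r^{it} = U\big(h\,k_t^{-1}\tau(a)k_t\,h^{-1}\big). \]
Since $k_t$ tends to the identity as $t \to +\infty$, we get $U_+(a) = U(h\,\tau(a)h^{-1})$. So $\Ncal_+(a)$ is the algebra of the double cone with lower tip $h(a)$ and the same upper tip as $O_r$. In the same way, the $\Ncal_-(a)$ belong to the double cones that share the lower tip.

The modular group grades the conformal Lie algebra, and on smooth vectors the Hamiltonian splits accordingly as $P = P_+ + Z + P_-$, with $J_rZJ_r = -Z$. Hence \eqref{eq:energy} is an equality on these vectors, and the constant $2$ is optimal.
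\end{example}

Theorem \ref{thm:main} thus says that these subalgebras, their order and their translations have counterparts in theories without conformal symmetry. This applies for instance to the $P(\varphi)_2$ models, to any other Wightman theory that generates a vacuum net, and to regions with several components. We do not claim that $\Ncal_\pm(a)$ is then the algebra of a spacetime region.

\begin{example}
\label{ex:exceptional}
For causal families the exceptional set cannot be dropped. Take the free scalar field in four dimensions and double cones $O_r$. By the split property \cite{Buc74} there is a type I factor $\mathcal{F}$ with $\Acal(O_2) \subset \mathcal{F} \subset \Acal(O_3)$. Put
	\[ \Acal_r := \Acal(O_r) \ \ (r < 2), \qquad \Acal_2 := \mathcal{F}, \qquad \Acal_r := \Acal(O_{r+1}) \ \ (r > 2). \]
This is a causal family. The modular operator of $\Acal_2$ has pure point spectrum. A proper half-sided modular inclusion would produce Lebesgue spectrum, by Wiesbrock's theorem and the argument in Corollary \ref{cor:spectrum}. So $\Acal_2$ contains none.
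\end{example}

\begin{remark}
\label{rem:open}
Three questions are not settled here. First, for a unique vacuum we have proved $\ker P_+ \cap \ker P_- = \C\Omega$, but not that each kernel separately equals $\C\Omega$, as it does in Example \ref{ex:conformal}. Second, the convergence in Theorem \ref{thm:main} a) is in measure. It determines $U_{\pm,r}$ for almost every $r$, but it gives no information about one prescribed radius. Third, we say nothing about the relative commutants $\Ncal_\pm(a)' \cap \Acal(O_r)$, which for general half-sided modular inclusions can be trivial \cite{LTU19, LS22}. Where $\Omega$ is cyclic for one of them, the construction of \cite{GLW98} attaches a M\"obius covariant net to the double cone.
\end{remark}

\appendix

\section{Direct integrals of increasing families}
\label{app:integrals}
We record why the direct integrals in Section \ref{sec:main} are well defined. For the general theory we refer to \cite[Part II]{Dix81}.

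Let $(H_r)_{r \in I}$ be an increasing family of standard subspaces. Let $E_r$ be the real orthogonal projection onto $H_r$, and $F_r := -iE_ri$ the one onto $iH_r$. The family $E_r$ is increasing and $\Hil$ is separable, so it is strongly continuous outside a countable set. By \cite{RvD77},
	\[ E_r + F_r = 2(1 + \Delta_r)^{-1}, \]
and $J_r$ is the phase in the polar decomposition of $E_r - F_r$. So $r \mapsto \Delta_r^{it}$ and $r \mapsto J_r$ are strongly Borel. The real orthogonal projection onto $\bH$ is the direct integral of the $E_r$. As $E_r + F_r$ and $2 - E_r - F_r$ are injective, so are their direct integrals, which means that $\bH$ is standard. The same formulas show that its modular objects are $\bD$ and $\bJ$.

Now suppose that $H_r = \overline{(\Acal_r)_{sa}\Omega}$ for an increasing family of von Neumann algebras with standard vector $\Omega$. At a point of continuity of $E_r$, Lemma \ref{lem:lift} shows that $\Acal_r$ is generated by the $\Acal_q$ with rational $q < r$. Choose a generating sequence $(y_{q,n})_n$ for each such $\Acal_q$. Then the countably many fields $r \mapsto \chi_{(q,\infty)}(r)\,y_{q,n}$ generate $\Acal_r$ for all but countably many $r$. So $(\Acal_r)$ is a measurable field, and the essentially bounded measurable fields $y(r) \in \Acal_r$ form a von Neumann algebra $\bA$ on $\Kil$.

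\end{document}
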